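\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M_+}
\renewcommand{\P}{\mathbb P}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\skw}{\operatorname{skew}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Global weak solutions of the equations of nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Convex integration; nonlinear elastodynamics; global weak solutions.}
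\subjclass[2020]{35D30, 35L72, 74B20.}

\begin{abstract}
We construct global weak solutions of periodic nonlinear elastodynamics in any dimension $d\geq2$, starting from an arbitrary $C^{1,\alpha}$ diffeomorphism and an arbitrary $C^\alpha$ velocity. The stored energy is frame-indifferent and becomes infinite under total compression. No convexity is assumed. The deformation is a homeomorphism at every time, and the energy is continuous and bounded. For a class of materials containing the Ciarlet--Geymonat and compressible neo-Hookean models, the energy can be kept for all time within any given distance of its initial value. The proof uses a time-dependent frequency truncation whose error is controlled by an artificial dissipation. Both are then removed by convex integration.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

We study the equations of motion of a hyperelastic body,
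\begin{equation}\label{el}
\left\{\aligned
&\partial_t^2y=\div DW(\nabla y),\\
&y(0)=y_0,\qquad \partial_ty(0)=v_0,
\endaligned\right.
\end{equation}
on the torus $\T^d=\R^d/\mathbb Z^d$, $d\geq2$. Here $y(t,x)\in\R^d$ is the deformation, $y-x$ is periodic, and the stored energy $W$ is defined on the set $\M$ of matrices with positive determinant. The Kirchhoff stress and the total energy are
\[
\tau(F):=DW(F)F^T,\qquad E(t):=\int_{\T^d}\frac12|\partial_ty|^2+W(\nabla y)\,dx .
\]
We write $E_0$ for the energy of the initial data.

Classical solutions of \eqref{el} exist for a short time under strong ellipticity \cite{HKM}, and they can break down \cite{John}. In one dimension DiPerna \cite{DiP} obtained global weak solutions by compensated compactness. In higher dimensions the global existence of weak solutions is a long-standing problem, see Ball \cite{Ball02} and Dafermos \cite{Daf}. There are two obstacles. The energy bound does not allow one to pass to the limit in $DW(\nabla y)$. Moreover, a realistic $W$ blows up as $\det F\to0$, and then the energy does not even bound the stress in $L^1$.

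We make the following assumptions.
\begin{itemize}
\item[(H1)] $W\in C^\infty(\M)$, $W\geq0$, and $W(QF)=W(F)$ for $Q\in SO(d)$. In particular $\tau$ is symmetric.
\item[(H2)] $W(F)\to\infty$ as $F$ tends to a singular matrix. Every matrix of rank $d-1$ has a neighborhood in which $\operatorname{dist}\big(DW(F),\R\cof F\big)\leq C(1+W(F))$.
\end{itemize}
The inequality in (H2) says that the most singular part of the stress is a pressure. For the sharp control of the energy we also assume that a very large uniaxial extension puts the body under tension in all directions.
\begin{itemize}
\item[(H3)] For each $K$ there is $C_K\geq1$ with the following property. If $\|F^{-1}\|\leq K$, $|n|=1$ and $G=(I+Mn\otimes n)F$, then $W(G)/M\to\infty$ as $M\to\infty$, and
\[
C_K^{-1}W(G)I\leq\tau(G)\leq C_KW(G)I\quad\text{for all sufficiently large }M.
\]
\end{itemize}

\begin{definition}[Weak solution]\label{def-weak}
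We call $y$ a global weak solution of \eqref{el} if
\begin{gather*}
y-x\in C([0,\infty);C^0\cap W^{1,1})\cap C^1([0,\infty);L^2),\\
W(\nabla y),\ DW(\nabla y)\in C([0,\infty);L^1),
\end{gather*}
each $y(t)$ is a homeomorphism with $\det\nabla y(t)>0$ a.e., the initial data are attained, and the equation holds in distributions.
\end{definition}

Throughout the paper $0<\alpha<1$ and
\begin{equation}\label{data}
y_0-x\in C^{1,\alpha}(\T^d),\qquad\det\nabla y_0>0,\qquad v_0\in C^\alpha(\T^d).
\end{equation}

\begin{theorem}[Global weak solutions]\label{thm-1}
Assume {\rm(H1)} and {\rm(H2)}. For all data \eqref{data}, system \eqref{el} has infinitely many global weak solutions with bounded energy. If {\rm(H3)} also holds, then for every $\ve>0$ infinitely many of them satisfy
\[
E_0\leq E(t)\leq E_0+\ve\qquad\text{for all }t\geq0 .
\]
\end{theorem}

\begin{remark}
Write $J=\det F$. Up to an additive constant, {\rm(H1)--(H3)} hold for the polyconvex energy of Ciarlet and Geymonat \cite{CG},
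\[
W(F)=a|F|^2+b|\cof F|^2+cJ^2-k\log J,\qquad a,c,k>0,\quad b\geq0 .
\]
Indeed, only the last term is singular, and its derivative is a multiple of $\cof F$. The first two terms have nonnegative Kirchhoff stress, and $|F|+|\cof F|\leq C(K)J$ when $\|F^{-1}\|\leq K$. The assumptions also hold for the neo-Hookean energy $aJ^{-2/d}|F|^2+c(J^2-2\log J)$.
\end{remark}

Theorem \ref{thm-1} follows from a more precise statement, in which the energy is prescribed.

\begin{theorem}\label{thm-2}
Assume {\rm(H1)}, {\rm(H2)} and \eqref{data}.

$(i)$ Continuous energy solutions: there is a bounded $e^{\rm l}\in C([0,\infty))$ with $e^{\rm l}(0)=E_0$ such that every $e\in C([0,\infty))$ with
\[
e(0)=E_0,\qquad e(t)>e^{\rm l}(t)\quad\text{for all }t>0,
\]
is the energy of a global weak solution of \eqref{el}.

$(ii)$ Almost conservative solutions: under {\rm(H3)}, for any $\ve>0$ one can take $e^{\rm l}\leq E_0+\ve$.

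$(iii)$ Conservative and dissipative solutions: under {\rm(H3)}, there are data $(y_1,v_1)$ with
\[
\|y_1-y_0\|_{C^0\cap W^{1,1}}+\|W(\nabla y_1)-W(\nabla y_0)\|_{L^1}+\|v_1-v_0\|_{L^2}
\]
arbitrarily small which have a global weak solution of constant energy. The same is true with strictly decreasing energy.
\end{theorem}

\begin{remark}
We do not obtain the exact inequality $E(t)\leq E_0$ for all data, and we do not claim any local entropy inequality. The multiplicity statement in Theorem \ref{thm-1} is false for $\ve=0$, since a solution of zero energy is at rest.
\end{remark}

\subsection{Review of related literature}

\subsubsection{Global existence in elastodynamics}
In the static case, singular polyconvex energies are covered by Ball's theory \cite{Ball77}. For small data on $\R^3$, global classical solutions exist under a null condition, by Agemi \cite{Ag} and Sideris \cite{Sid}. For large data the closest result is due to Demoulini, Stuart and Tzavaras \cite{DST}. They construct measure-valued solutions on $\T^3$ for polyconvex energies of polynomial growth, without the constraint $\det\nabla y>0$. Weak solutions are known once viscosity \cite{FD}, or viscosity and second gradients \cite{BKS}, are added to the model. We know of no earlier theorem giving global weak solutions of \eqref{el} for general large data and such materials, even without a condition on the energy.

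\subsubsection{Convex integration for fluids}
De Lellis and Sz\'ekelyhidi \cite{DS09,DS10} brought convex integration to the Euler equations. Wiedemann \cite{Wie} obtained global weak solutions for all data, with an initial jump of the energy. Admissible solutions were found for a dense set of data in \cite{SW}. For recent work on their existence see \cite{CZZ26,Adm}, and \cite{BM} in the compressible case. Our starting point is the paper of Cheskidov, Zeng and Zhang \cite{CZZ}, which builds on \cite{CZZ24} and produces Navier--Stokes and MHD flows with prescribed data and continuous decreasing energy.

\subsubsection{Convex integration in elasticity}
M\"uller and \v Sver\'ak \cite{MS} used laminates to construct irregular solutions of elliptic systems. Kim and Koh \cite{KK} treated one-dimensional dynamics with non-monotone stress. Mao and Qu \cite{MQ} proved non-uniqueness for a nonlinear Lam\'e system. These works do not address the multi-dimensional problem with arbitrary data and singular $W$.

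\subsection{$\Lambda$-approximation and thin layers}

We take two ideas from \cite{CZZ}. The first is to truncate the nonlinearity at a time-dependent wavenumber $\Lambda(t)$ which is infinite at $t=0$. This gives a smooth approximate solution with the exact data and an error that vanishes initially. The second is to use the dissipation of the approximate system to control the energy cost of convex integration.

System \eqref{el} has no dissipation, so we supply one. We add a symmetric friction stress of size $\ve$ in $L^1$, placed where the strain rate $D$ is largest. It dissipates at the rate $\ve\|D\|_{L^\infty}$. (A related term appears in the theory of thick fluids \cite{Rod}.) Hence $\int_0^\infty\|D\|_{L^\infty}dt$ is finite, and $\nabla y$ stays in a compact subset of $\M$. We raise $\Lambda$ whenever the strain has changed by a fixed small amount. Each such event consumes a fixed amount of energy, so there are finitely many.

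The friction is then treated as a Reynolds stress. Its compressive part is carried by thin, fast, strongly compressed layers, which exist precisely because $W$ is singular. Its tensile part is carried by thin, strongly stretched layers. Frame-indifference forces the Kirchhoff stress to be symmetric, and we keep this symmetry exactly at every step. The energy is adjusted by a spatially constant pressure, a device familiar from the compressible Euler equations \cite{DS10,Chi}.

\medskip
{\bf Notations.} For matrices, $|\cdot|$ is the Frobenius norm and $\|\cdot\|$ the operator norm. A symmetric matrix is written $R=R_+-R_-$ in terms of its positive and negative parts. The functions $\tr R_\pm$ are convex and $1$-homogeneous. Divergences are taken row by row, and $\|\cdot\|_p$ is the norm of $L^p(\T^d)$. Integrals without a domain are over $\T^d$. The operator $\P_{<\Lambda}$ has multiplier $\varphi(k/\Lambda)$, where $\varphi$ is smooth and radial, equals $1$ for $|k|\leq1$ and vanishes for $|k|\geq2$. On deformations it acts on $y-x$. The symmetric inverse divergence $\cR$ is defined in the Appendix.

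\section{Convex integration scheme}

A \emph{motion} is a smooth map $y(t,x)$ with $y-x$ periodic and $\det\nabla y>0$. Each $y(t)$ is a covering of $\T^d$ of degree one, hence a diffeomorphism. We write $F=\nabla y$, $J=\det F$ and $v=\partial_ty$. A \emph{relaxed solution} is a motion together with a smooth periodic matrix field $S$ such that
\begin{equation}\label{relax}
\partial_t^2y=\div S,\qquad R:=\tau(F)-SF^T\ \text{ is symmetric.}
\end{equation}
We call $R$ the Reynolds stress. Note that $DW(F)-S=RF^{-T}$.

The Eulerian fields of a motion are
\[
V=v\circ y^{-1},\qquad D=\tfrac12(\nabla V+\nabla V^T),\qquad\rho=J^{-1}\circ y^{-1},\qquad T=(J^{-1}\tau(F))\circ y^{-1}.
\]
Recall the Piola identity $\div((M\circ y)\cof F)=J(\div M)\circ y$. It shows that \eqref{relax} is equivalent to $R=J\,R^E\circ y$, where $R^E$ is symmetric and
\begin{equation}\label{relaxE}
\div R^E=f[y]:=\div T-\rho(\partial_tV+V\cdot\nabla V).
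\end{equation}
We have $\int\tr R_\pm=\int\tr R^E_\pm$. The force $f[y]$ has mean zero exactly when $\int\partial_t^2y=0$.

\subsection{Initialization}

\begin{theorem}\label{thm-init}
Assume {\rm(H1)} and \eqref{data}. There are relaxed solutions on $(0,\infty)$ with
\begin{equation}\label{init}
(y,F,v,R)(t)\to(y_0,\nabla y_0,v_0,0)\quad\text{uniformly as }t\to0^+,
\end{equation}
of each of the following two kinds.
\begin{itemize}
\item[(i)] $R>0$, and $F$, $F^{-1}$, $v$, $R$ are bounded.
\item[(ii)] Given $\ve\in(0,1)$, there is $K$ such that for every $\ve'\in(0,\ve]$ one can arrange, for all $t>0$,
\[
\|F^{-1}\|<K,\qquad E(t)\leq E_0+3\ve,\qquad\int\tr R_+\leq C_d\ve,\qquad\int\tr R_-\leq C_d\ve' .
\]
\end{itemize}
\end{theorem}

It is important that $K$ does not depend on $\ve'$, because the cost of removing $R_-$ depends on $K$.

\subsection{Main iterative estimates}

We fix constants $K$ and $A$ in one of two ways:
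\begin{equation}\label{KA}
K=0,\quad A=1;\qquad\text{or, if (H3) holds,}\qquad K>0,\quad A=10\,d\,C_K^2(1+K).
\end{equation}
A \emph{state} is a pair $u=(F,S)$ with $F\in\M$ and $SF^T$ symmetric. With $R=R(u)$ as in \eqref{relax}, put
\[
\cU:=\{R>0\}\cup\{\|F^{-1}\|<K\},\qquad\cN(u):=\tr R_++|R_+F^{-T}|+A\tr R_- .
\]
The set $\cU$ is open in the set of states, and on it
\begin{equation}\label{Ncontrols}
|DW(F)-S|\leq\cN(u),\qquad|\tr R|\leq\cN(u).
\end{equation}
A \emph{subsolution} is a relaxed solution on $(0,\infty)$ with values in $\cU$. For a subsolution we define
\[
\mathsf N(t):=\int\cN(F,S),\qquad m(t):=A\int\tr R_-,\qquad\cE(t):=E(t)+\frac12\int\tr R .
\]
Let $\gamma:=1-\frac1{16d}$.

\begin{proposition}[Main iteration]\label{prop}
Assume {\rm(H1)}, {\rm(H2)} and \eqref{KA}. Let $(y,S)$ be a subsolution and let $\eta:(0,\infty)\to(0,\infty)$ be continuous. Then there is a subsolution $(y',S')$ such that, at every $t>0$,
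\begin{align}
&\mathsf N'\leq\gamma\mathsf N+\eta,\label{A}\\
&\|v'-v\|_2^2+\|S'-S\|_1+\|W(F')-W(F)\|_1\leq\mathsf N+\eta,\label{B}\\
&\|y'-y\|_\infty+\|F'-F\|_1+\|\cof F'-\cof F\|_1\leq\eta,\label{C}\\
&|\cE'-\cE|+m'\leq m+\eta.\label{D}
\end{align}
\end{proposition}

Theorem \ref{thm-init} is proved in Section \ref{sec-L}, and Proposition \ref{prop} in Sections \ref{sec-layers} and \ref{sec-pert}.

\section{The $\Lambda$-elastodynamics system}\label{sec-L}

\subsection{The initial layer}\label{subsec-layer}

Let $S_0=DW(\nabla y_0)\in C^\alpha$. Near the initial time we take $\Lambda(t)=1/t$ and set
\[
y(t):=\P_{<1/t}\Big(y_0+tv_0+\frac{t^2}2\div S_0\Big).
\]
For $j=1,2$, the operator $t^j\partial_t^j\P_{<1/t}$ is a smooth multiplier at scale $1/t$, supported in $1\leq t|k|\leq2$. The Littlewood--Paley description of H\"older spaces therefore gives
\[
\|\nabla y-\nabla y_0\|_{C^{\alpha/2}}+\|\partial_ty-v_0\|_\infty\leq Ct^{\alpha/2},\qquad\partial_t^2y=\div\P_{<1/t}S_0+h,
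\]
where $h$ has frequencies in that annulus and $\|h\|_\infty\leq Ct^{\alpha-1}$. So $y$ is a motion for small $t>0$, and $\partial_t^2y=\div\tilde S$ with
\[
\tilde S=\P_{<1/t}S_0+\nabla\Delta^{-1}h\to S_0\quad\text{in }C^{\alpha/2}.
\]
Since $S_0(\nabla y_0)^T$ is symmetric, $J^{-1}\skw(\tilde SF^T)\to0$ in $C^{\alpha/2}$. Lemma \ref{lem-sym} now yields a relaxed solution on some interval $(0,t_0]$ which satisfies \eqref{init}.

\begin{proof}[Proof of Theorem \ref{thm-init} (i)]
Take a smooth $\vartheta:(0,\infty)\to(0,t_0]$ which equals $t$ for $t\leq t_0/2$ and is constant for $t\geq t_0$. The motion
\[
\tilde y(t)=y(\vartheta(t))+(t-\vartheta(t))\int v_0
\]
has $\int\partial_t^2\tilde y=0$, and it is a uniform translation for $t\geq t_0$. As its Eulerian Reynolds stress take
\[
\chi R^E+(1-\chi)\cR f[\tilde y]+p(t)I,
\]
where $\chi(t)$ is a cutoff supported in $[0,t_0/2)$ and equal to $1$ near $0$. The sum of the first two terms is bounded and tends to zero uniformly as $t\to0$. So the stress is positive definite for a suitable smooth bounded $p$ with $p(0^+)=0$.
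\end{proof}

\subsection{The truncated system with friction}

Fix $0<\ve'\leq\ve<1$ and define
\[
g_0(D):=\ve|D_-|+\ve'|D|,\qquad\Phi(V):=\|g_0(D)\|_\infty .
\]
The function $g_0$ is convex and positively $1$-homogeneous. Since $\partial_t|F\xi|^2=2(D\circ y)F\xi\cdot F\xi$, every motion satisfies, for $t>s$,
\begin{equation}\label{stretch}
\|F^{-1}(t)\|\leq\|F^{-1}(s)\|\exp\int_s^t\|D_-\|_\infty,\qquad\|F(t)\|\leq\|F(s)\|\exp\int_s^t\|D\|_\infty .
\end{equation}

\begin{lemma}[One stage]\label{lem-stage}
For each $K'$ there is $\delta\in(0,1)$ with the following property. Let $y^0$ be a smooth deformation with $\det\nabla y^0>0$ and $\|(\nabla y^0)^{\pm1}\|\leq K'$. Let $V^0$ be a trigonometric polynomial and let $\eta>0$. Then there is a relaxed solution on some interval $[0,t_1]$, with $y(0)=y^0$ and $V(0)=V^0$, such that $V(t)$ is a trigonometric polynomial and
\begin{gather}
E(t)+\int_0^t\Phi(V)\leq E(0)+12\eta,\label{stage-E}\\
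\int\tr R_+\leq C_d\ve,\qquad\int\tr R_-\leq C_d\ve'.\label{stage-R}
\end{gather}
Moreover, either $t_1=1$ or $\int_0^{t_1}\|D\|_\infty=\delta$.
\end{lemma}

\begin{proof}
{\bf Step 1: Choice of the wavenumber.} Consider any motion starting at $y^0$ with $\int_0^t\|D\|_\infty\leq\delta<1$. By \eqref{stretch}, $\|F^{\pm1}\|\leq3K'$, so $\rho$ is bounded above and below. Let $F^0=\nabla y^0$. From $\partial_tF=(\nabla V\circ y)F$ and Korn's inequality $\|\nabla V\|_2\leq\sqrt2\|D\|_2$ we get $\|F(t)-F^0\|_1\leq C(K')\delta$. Hence $T(t)$ is within $C(K')\delta$ in $L^1$ of
\[
\big(\tau(F^0)/\det F^0\big)\circ y(t)^{-1},
\]
whose Lipschitz constant is at most $C(y^0,K')$. We can therefore fix $\delta$, independently of $y^0$, and then $\Lambda$, so that for all such motions
\begin{equation}\label{trunc}
\|T-\P_{<\Lambda}T\|_1\leq C(K')\delta+C(y^0,K')\Lambda^{-1}\leq\ve' .
\end{equation}

\smallskip
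{\bf Step 2: The system.} Let $X_N$ be the space of real trigonometric vector fields with frequencies $|k_i|\leq N$, where $N$ is large and $V^0\in X_N$. Mollifying $g_0$ with an even kernel gives a smooth convex $g>0$ on symmetric matrices such that
\begin{equation}\label{g}
g_0\leq g\leq g_0+\eta,\qquad\nabla g(D):H\leq g_0(H)\quad\text{for all symmetric }D,H .
\end{equation}
The functional $\Phi_p(V):=\|g(D)\|_p$ is smooth and convex on $X_N$. As $X_N$ is finite-dimensional, we can choose $p=p(N)<\infty$ with $\|g_0(D)\|_\infty\leq2\|g_0(D)\|_p$ on $X_N$. Thus
\[
\tfrac12\Phi\leq\Phi_p\leq\Phi+\eta .
\]
Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,0]$ and $\Psi'=1$ on $[\eta,\infty)$. Let $\ell(t)\geq0$ be smooth, with $\ell(0)=\Phi(V^0)+\eta$ and $\int_0^1\ell\leq\eta$. The friction stress is
\[
Z:=w\,\nabla g(D),\qquad w:=4\Psi'(\Phi_p-\ell)\,\big(g(D)/\Phi_p\big)^{p-1}.
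\]
Then $w\geq0$, $\int w\leq4$ and $\int Z:\nabla U=4\Psi'\,d\Phi_p(V)[U]$. The threshold $\ell$ ensures that $Z=0$ at $t=0$.

With $b:=V\cdot\nabla V$, the $\Lambda$-elastodynamics system for $y$ and $V(t)\in X_N$ is
\begin{equation}\label{Lsys}
\partial_ty=V\circ y,\qquad\int\rho(V_t+b)\cdot U+\int(\P_{<\Lambda}T+Z):\nabla U=0\quad\text{for all }U\in X_N .
\end{equation}
Here $\int\rho\,\phi=\int\phi\circ y\,dx$. If $k_\Lambda$ is the kernel of $\P_{<\Lambda}$, then
\begin{equation}\label{PT}
\P_{<\Lambda}T(z)=\int k_\Lambda(z-y(x))\,\tau(F(x))\,dx .
\end{equation}
So \eqref{Lsys} is a smooth ODE for $(y-x,V)$ in $C^j\times X_N$, for every $j\geq1$. The map $y$ is $y^0$ followed by the flow of $V$. Hence the solution is a motion, and it continues as long as $V$ is bounded. We stop it at the first time $t_1$ at which $t=1$ or $\int_0^t\|D\|_\infty=\delta$.

\smallskip
{\bf Step 3: Energy estimate.} By convexity, $d\Phi_p(V)[V]\geq\Phi_p(V)-\eta$. Separating the cases $\Phi_p-\ell\geq\eta$ and $\Phi_p-\ell<\eta$, we obtain $\int Z:\nabla V\geq4(\Phi_p-\ell-2\eta)$. Taking $U=V$ and using \eqref{trunc},
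\[
\frac{dE}{dt}=\int(T-\P_{<\Lambda}T-Z):D\leq\Phi-2\Phi+4\ell+8\eta .
\]
This proves \eqref{stage-E} and shows that the solution reaches $t_1$.

\smallskip
{\bf Step 4: Bound on the strain rate.} From now on $C$ may depend on everything except $N$ and $p$. We have $\|V\|_2+\|\P_{<\Lambda}T\|_{C^1}\leq C$, and $\|b\|_2\leq C\Phi$ by Lemma \ref{lem-adv}. Write $\psi(t)=\Psi(\Phi_p-\ell)$, so that $\Phi\leq C(1+\psi)$. Taking $U=V_t$ gives
\[
\frac12\int\rho|V_t|^2+4\dot\psi\leq C(1+\Phi^2)\leq C(1+\Phi)(1+\psi).
\]
Since $\int_0^{t_1}\Phi\leq C$, Gronwall's inequality yields
\begin{equation}\label{second}
\sup_{[0,t_1]}\Phi+\int_0^{t_1}\|V_t\|_2^2\leq C .
\end{equation}
Korn's inequality in $L^{2d}$ and Sobolev's embedding then give $\|V\|_\infty+\|\nabla V\|_2+\|b\|_2\leq C$.

\smallskip
{\bf Step 5: Bound on the acceleration.} Differentiate \eqref{Lsys} in time, take $U=V_t$, and use $\rho_t=-\div(\rho V)$:
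\[
\frac12\frac d{dt}\int\rho|V_t|^2=-\int\rho V\cdot\nabla\Big(\frac12|V_t|^2+b\cdot V_t\Big)-\int\rho\,b_t\cdot V_t-\int\partial_t(\P_{<\Lambda}T+Z):\nabla V_t .
\]
Bernstein's inequality gives $\|\nabla V_t\|_2+\|b_t\|_2\leq CN\|V_t\|_2$ and $\|\nabla b\|_2\leq CN$. Formula \eqref{PT} gives $\|\partial_t\P_{<\Lambda}T\|_\infty\leq C$. The friction term satisfies
\[
\int Z_t:\nabla V_t=4\Psi''\,(\dot\Phi_p-\dot\ell)\dot\Phi_p+4\Psi'\,d^2\Phi_p[V_t,V_t]\geq-\Psi''\dot\ell^{\,2}\geq-C .
\]
Therefore $Y=1+\int\rho|V_t|^2$ obeys $\dot Y\leq CNY$. Also $Y(0)\leq C$, because $Z(0)=0$. Integrating in time and using \eqref{second}, we find
\[
Y(t)\leq C+CN\int_0^{t_1}Y\leq CN .
\]
So $\mathsf a:=\rho(V_t+b)$ satisfies $\|\mathsf a(t)\|_2\leq CN^{1/2}$ at every time.

\smallskip
{\bf Step 6: The Reynolds stress.} Let $\mathcal F_N$ be the Fej\'er operator, with multiplier $\prod_i(1-|k_i|/N)_+$. Its kernel is a probability density, and its multiplier differs from $1$ by at most $C|k|/N$. By \eqref{Lsys}, $\mathcal F_N\mathsf a=\div\mathcal F_N(\P_{<\Lambda}T+Z)$. Hence \eqref{relaxE} holds with
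\[
R^E:=T-\mathcal F_N(\P_{<\Lambda}T+Z)-\cR(\mathsf a-\mathcal F_N\mathsf a).
\]
By \eqref{trunc} and Step 5, for large $N$,
\[
\|R^E+\mathcal F_NZ\|_1\leq\ve'+CN^{-1}+CN^{-1/2}\leq2\ve' .
\]
In \eqref{g}, take $H$ to be plus or minus a spectral projection of $Z$. This gives $\tr Z_+\leq\sqrt d\,\ve'w$ and $\tr Z_-\leq2\sqrt d\,\ve w$. Now \eqref{stage-R} follows from Jensen's inequality.
\end{proof}

\subsection{Concatenation of the stages}

\begin{proof}[Proof of Theorem \ref{thm-init} (ii)]
Choose $L>\sup\|(\nabla y_0)^{\pm1}\|$ and put
\[
K=2L\exp\frac{E_0+2}\ve,\qquad K'=L\exp\frac{E_0+2}{\ve'} .
\]
Decrease $t_0$ in Subsection \ref{subsec-layer} so that $\|F^{\pm1}\|<L$, $E<E_0+\ve$ and $\|R\|_1<\ve'$ on $(0,t_0]$.

We may assume that $V(t_0)$ is a trigonometric polynomial. To see this, replace $V$ on $[t_0/2,t_0]$ by $V-\chi(t)(V-\P_{<M}V)$, where $\chi=0$ near $t_0/2$ and $\chi(t_0)=1$. Let $y^M$ be the resulting motion, translated at each time so that $\int(y^M-y)=0$. Then $y^M\to y$ in $C^\infty$ as $M\to\infty$. With the stress $R^E+\cR(f[y^M]-f[y])$, the strict inequalities above persist for large $M$.

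Starting at $t_0$, apply Lemma \ref{lem-stage} repeatedly, with $12\eta=2^{-j}\ve$ at stage $j\geq1$. Adding the inequalities \eqref{stage-E}, we get
\[
E(t)+\int_{t_0}^t\Phi\leq E_0+2\ve .
\]
By \eqref{stretch}, $\|F^{\pm1}\|\leq K'$ and $\|F^{-1}\|\leq K/2$. So the lemma applies at every stage with the same $\delta$. At most $(E_0+2)/(\ve'\delta)$ stages are shorter than $1$, and the stages cover $[t_0,\infty)$.

It remains to smooth the junctions, where $y$ and $\partial_ty$ are continuous but $\partial_t^2y$ and $R^E$ may jump. Let $\chi(t)\in[0,1]$ be a cutoff equal to $1$ near one junction and vanishing near the others. Let $\omega_\nu$ be an even mollifier in time, and write $\phi^\nu=(1-\chi)\phi+\chi\,\omega_\nu*\phi$. As $\nu\to0$,
\[
y^\nu\to y\ \text{ in }C^1_tC^3_x,\qquad\partial_t^2y^\nu-(\partial_t^2y)^\nu\to0\ \text{ uniformly}.
\]
Also $\int\partial_t^2y^\nu=0$, since the mean of $y-x$ is affine in $t$. So $f[y^\nu]-(f[y])^\nu$ has mean zero and tends to zero uniformly. We use the motion $y^\nu$ with the stress
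\[
(R^E)^\nu+\cR\big(f[y^\nu]-(f[y])^\nu\big).
\]
By the convexity of $\tr R_\pm$, all the asserted bounds hold for small $\nu$, after doubling $C_d$.
\end{proof}

\section{Compressed and stretched layers}\label{sec-layers}

\subsection{Building blocks}

A building block has three parameters: a unit vector $\xi$, a speed $c\geq0$, and a lateral stress $\mu\geq0$. Given a state $u=(F,S)$, set
\[
n=\frac{F^{-T}\xi}{|F^{-T}\xi|},\quad a=\frac n{|F^{-T}\xi|},\quad\kappa=c^2|a|^2,\quad\Pi=n\otimes n,\quad\Pi^\perp=I-\Pi,\quad\Sigma=SF^T,
\]
and
\[
\Gamma:=\big(\kappa\Pi+\mu\Pi^\perp+\Pi\Sigma\Pi^\perp\big)F^{-T}.
\]
Then $a\otimes\xi=\Pi F$, and we have the Rankine--Hugoniot relation
\begin{equation}\label{RH}
\Gamma\xi=c^2a .
\end{equation}
For $s<1$ define
\[
u_s=(F_s,S_s):=(F-s\,a\otimes\xi,\ S-s\Gamma).
\]
Here $F_s=(I-s\Pi)F\in\M$. Multiplying out $S_sF_s^T$ gives
\begin{equation}\label{Rs}
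R(u_s)=\tau(F_s)-\Sigma+s(\Sigma-\Pi^\perp\Sigma\Pi^\perp)+\kappa s(1-s)\Pi+\mu s\Pi^\perp .
\end{equation}
This matrix is symmetric, so $u_s$ is a state.

\subsection{Choice of the profile}

Let $H(u):=W(F)+\frac12\tr R$, and let $\langle\cdot\rangle$ denote the average over a period.

\begin{lemma}\label{lem-lam}
Let $u\in\cU$ and $\eta>0$. There are parameters $\xi,c,\mu$ and a smooth $1$-periodic function $\sigma<1$ with $\langle\sigma\rangle=0$ such that $u_s\in\cU$ for all $s$ in the range of $\sigma$, and
\begin{align}
&\langle\cN(u_\sigma)\rangle<\gamma\cN(u)+\eta,\label{a}\\
&\big\langle\kappa\sigma^2+|S_\sigma-S|+|W(F_\sigma)-W(F)|\big\rangle<\cN(u)+\eta,\label{b}\\
&\big\langle|F_\sigma-F|+|\cof F_\sigma-\cof F|\big\rangle<\eta,\label{c}\\
&\big|\langle\tfrac12\kappa\sigma^2+H(u_\sigma)\rangle-H(u)\big|+A\langle\tr R_-(u_\sigma)\rangle<A\tr R_-(u)+\eta.\label{d}
\end{align}
\end{lemma}

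\begin{proof}
If $\cN(u)=0$, take $\sigma=0$. Otherwise we use a step function equal to $s_1$ on a fraction $\theta$ of the period and to
\[
s_0=-\frac{\theta s_1}{1-\theta}
\]
on the rest. We check that $u_s\in\cU$ for all $s$ between $s_0$ and $s_1$. A fine mollification of the step function then proves the lemma.

In both cases below $\langle|\sigma|\rangle=2\theta|s_1|\to0$. This gives \eqref{c}, since $F_s$ and $\cof F_s$ are affine in $s$. Any unit vector $n$ can be obtained by taking $\xi=F^Tn/|F^Tn|$. Let $(r_i,n_i)$ be orthonormal eigenpairs of $R=R(u)$, so that
\begin{equation}\label{eig}
|R_+F^{-T}|^2=\sum_i(r_i)_+^2|F^{-1}n_i|^2 .
\end{equation}

\smallskip
{\bf (i) Compressed layers: $A\tr R_-\leq\frac12\cN(u)$.} One of $\tr R_+$ and $|R_+F^{-T}|$ is at least $\frac14\cN(u)$. Let $(r,n)$, with $r>0$, be the eigenpair that contributes most to it. Halving $r$ lowers that quantity by at least the fraction $\frac3{8d}$ and does not increase the other. Thus replacing $R$ by $R-\frac r2\Pi$, with $F$ fixed, lowers $\cN$ to at most $\gamma\cN(u)$.

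Let $\phi(s)=W(F_s)$. The matrix $F_1=\Pi^\perp F$ has rank $d-1$, and
\[
(\cof F_s)F^T=J\big(\Pi+(1-s)\Pi^\perp\big),\qquad\phi'(s)=-DW(F_s)F^T:\Pi .
\]
So (H2) gives $\phi(s)\to\infty$ as $s\to1$, and
\begin{equation}\label{pressure}
DW(F_s)F^T=-\phi'(s)\big(\Pi+(1-s)\Pi^\perp\big)+O(1+\phi(s)),\qquad0\leq s<1 .
\end{equation}

Fix a small $\delta\in(0,\frac14)$ and let $\kappa\to\infty$. Put
\[
\mu=\delta\kappa,\qquad\theta=\frac r{2\kappa},\qquad s_1=\min\{s\geq0:\phi'(s)=(1-\delta)\kappa\}.
\]
The point $s_1$ exists because $\phi'$ is unbounded above. We have $s_1\to1$ and $\kappa s_0\to-r/2$. For each $s'<1$,
\[
\max_{[0,s_1]}\phi\leq\max_{[0,s']}\phi+(1-s')\kappa,
\]
and hence $\max_{[0,s_1]}\phi=o(\kappa)$. By \eqref{pressure}, uniformly for $s\in[0,s_1]$,
\begin{equation}\label{key}
(DW(F_s)-S_s)F^T=\big(\kappa s-\phi'(s)\big)\Pi+\big(\delta\kappa s-(1-s)\phi'(s)\big)\Pi^\perp+o(\kappa).
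\end{equation}
The matrix $R(u_s)$ is obtained by multiplying \eqref{key} on the right by $I-s\Pi$. We verify that $u_s\in\cU$, for large $\kappa$, on three intervals.
\begin{itemize}
\item On $[1-\frac\delta2,s_1]$ both coefficients in \eqref{key} are at least $\delta\kappa/4$. So the $nn$ entry of the symmetric matrix $R(u_s)$ is at least $(1-s)\delta\kappa/8$, and its lateral block is at least $\frac{\delta\kappa}8\Pi^\perp$. Also $|\Pi^\perp R(u_s)n|=(1-s)\,o(\kappa)$. Hence $R(u_s)>0$.
\item On $[0,1-\frac\delta2]$, \eqref{Rs} gives $R(u_s)\geq R+s(\frac{\delta\kappa}2-C_\delta)I$. This is positive if $R>0$. Otherwise $\|F^{-1}\|<K$. Then $\|F_s^{-1}\|<K$ on an interval $[0,s']$ independent of $\kappa$, and $R(u_s)>0$ for $s\geq s'$.
\item On $[s_0,0]$ we have $F_s=F+o(1)$ and $R(u_s)=R+\kappa s(\Pi+\delta\Pi^\perp)+o(1)$, with $\kappa s\geq-\frac r2-o(1)$. For small $\delta$, whichever of the conditions $R>0$ and $\|F^{-1}\|<K$ holds at $u$ persists.
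\end{itemize}

We now compute the averages. The constants in $O(\delta)$ depend only on $u$ and $A$. At $s_0$ we have $R(u_{s_0})=R-\frac r2\Pi+O(\delta)+o(1)$. At $s_1$ the right-hand side of \eqref{key} is $\delta\kappa I+o(\kappa)$, and $R(u_{s_1})>0$. Therefore
\[
\theta\cN(u_{s_1})=O(\delta)+o(1),\qquad\theta W(F_{s_1})=o(1).
\]
Furthermore,
\[
\langle\kappa\sigma^2\rangle=\frac r2+o(1),\qquad\langle|S_\sigma-S|\rangle=2\theta s_1|\Gamma|=r|F^{-1}n|+O(\delta)+o(1).
\]
These relations give \eqref{a} and \eqref{b} for small $\delta$ and large $\kappa$. They also give \eqref{d}: up to $O(\delta)+o(1)$, the kinetic energy gains $r/4$, the term $\frac12\tr R$ loses $r/4$, and $R_-$ is unchanged.

\smallskip
{\bf (ii) Stretched layers: $A\tr R_->\frac12\cN(u)$.} Now $\|F^{-1}\|<K$, so (H3) is available. Let $-\beta$ be the smallest eigenvalue of $R$. Then
\[
\frac{\cN(u)}{2d}\leq A\beta\leq\cN(u).
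\]
Let $n$ be an eigenvector orthogonal to the one chosen for $-\beta$. Let $M\to\infty$, write $W_M=W(F_{-M})$, and put
\[
c=0,\qquad s_1=-M,\qquad\mu=\frac{W_M}{2C_KM},\qquad\theta=\frac{2C_K\beta}{W_M}.
\]
By (H3), $\theta M\to0$. Thus $s_0\to0^+$ and $\mu s_0\to\beta$. For $s\leq0$ we have $\|F_s^{-1}\|\leq\|F^{-1}\|$. Hence $\|F_s^{-1}\|<K$ on all of $[s_1,s_0]$ when $M$ is large.

By \eqref{Rs}, $R(u_{s_0})\to R+\beta\Pi^\perp$. Compared with $R$, this matrix has $\tr R_-$ smaller by at least $\beta$. By \eqref{eig}, the sum of the other two terms of $\cN$ grows by at most $d(1+K)\beta$. At the other endpoint,
\[
R(u_{s_1})=\tau(F_{-M})-\frac{W_M}{2C_K}\Pi^\perp+O(M).
\]
By (H3), $0<R(u_{s_1})\leq2C_KW_MI$ for large $M$. Consequently
\[
\theta\tr R(u_{s_1})\leq4dC_K^2\beta,\qquad\theta\cN(u_{s_1})\leq4dC_K^2(1+K)\beta .
\]
The choice of $A$ gives $\limsup\langle\cN(u_\sigma)\rangle\leq\cN(u)-\frac12A\beta\leq\gamma\cN(u)$, which proves \eqref{a}. The upper limit of the left-hand side of \eqref{b} is at most $2\sqrt dK\beta+2C_K\beta\leq A\beta$. Finally,
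\[
\limsup|\langle H(u_\sigma)\rangle-H(u)|\leq\Big(2C_K+\frac d2+2dC_K^2\Big)\beta\leq A\beta,
\]
while $\limsup\langle\tr R_-(u_\sigma)\rangle\leq\tr R_--\beta$. This proves \eqref{d}.
\end{proof}

\section{Perturbations and the new Reynolds stress}\label{sec-pert}

We now prove Proposition \ref{prop}.

\subsection{Localization}

Apply Lemma \ref{lem-lam} at each point $(t,x)$, to the state $u=(F,S)(t,x)$ and with tolerance $\eta(t)/2$. Its conclusions are open conditions. So they hold, with the same $\xi,c,\mu,\sigma$, in a neighborhood of that point in $(0,\infty)\times\T^d$. The quantities $a,\kappa,\Gamma$ are then smooth functions on this neighborhood.

To obtain estimates at every time we use a tilted version of the shifted grids of \cite{DS10}. A \emph{cell} is a closed dyadic cube of side at most $\frac12$ in the coordinates $(t+x_1,x)$. The family of cells is invariant under $x\mapsto x+k$, $k\in\mathbb Z^d$, and each cell embeds in $\R\times\T^d$. Let $\{Q_i\}_{i\geq1}$ be the maximal cells contained in one of the above neighborhoods. They have disjoint interiors and cover $(0,\infty)\times\T^d$. By the Lebesgue number lemma, only finitely many meet any compact time interval. Each $Q_i$ inherits the parameters of one neighborhood containing it.

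No face of a cell lies in a time slice. So there are cutoffs $\chi_i\in C_c^\infty(\operatorname{int}Q_i;[0,1])$ for which
\[
\sup_t\big|\{x:(t,x)\in Q_i,\ \chi_i(t,x)\neq1\}\big|
\]
is as small as we wish. The function $\chi_i\sigma$ takes values in the range of $\sigma$. Hence $u_{\chi_i\sigma}$ stays in a compact subset of $\cU$ on $Q_i$, independent of $\chi_i$.

Replace $\sigma$ by $\chi_i\sigma$ in \eqref{a}--\eqref{d} and integrate over a time slice of $Q_i$. We choose $\chi_i$ so that this replacement costs at most $2^{-i-2}\min_{Q_i}\eta$. After summing over $i$, the integrated inequalities hold at every time with tolerance $\frac34\eta(t)$.

\subsection{Deformation and stress perturbations}

Fix a cell and drop the index. Let $\sigma_1,\sigma_2$ be the periodic functions of mean zero with $\sigma_1'=\sigma$ and $\sigma_2'=\sigma_1$. All profiles are evaluated at $\lambda(\xi\cdot x-ct)$, on a lift of the cell. Define
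\[
B=\lambda^{-2}\chi\sigma_2\,a\otimes\xi,\qquad\Xi_{jk}=\lambda^{-1}\sum_l\partial_l\big(\chi\sigma_1(\Gamma_{jk}\xi_l-\Gamma_{jl}\xi_k)\big),
\]
and set, in this cell,
\[
y':=y-\div B,\qquad\tilde S:=S-\partial_t^2B-\Xi .
\]
By antisymmetry $\div\Xi=0$, so $\partial_t^2y'=\div\tilde S$ exactly. Using \eqref{RH}, we find
\begin{equation}\label{expand}
F'=F_{\chi\sigma}+O(\lambda^{-1}),\qquad v'=v+c\chi\sigma a+O(\lambda^{-1}),\qquad\tilde S=S_{\chi\sigma}+O(\lambda^{-1}),
\end{equation}
and $y'=y+O(\lambda^{-1})$. The remainders in \eqref{expand} have spatial gradients of size $O(1)$, while $\nabla F'$ and $\nabla\tilde S$ are $O(\lambda)$. For large $\lambda$, $y'$ is a motion.

Since $S_{\chi\sigma}F_{\chi\sigma}^T$ is symmetric, the field $\skw(\tilde SF'^T)/\det F'$ is $O(\lambda^{-1})$ and has gradient $O(1)$. Its $C^{1/2}_x$ norm is therefore $O(\lambda^{-1/2})$.

We perform this construction in every cell $Q_i$, with frequency $\lambda_i$. Let $S'$ be obtained from $(y',\tilde S)$ by Lemma \ref{lem-sym}. Then $(y',S')$ is a relaxed solution.

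\subsection{Verification of the iterative estimates}

Fix an interval $I_j=[2^j,2^{j+1}]$, $j\in\mathbb Z$. Let the frequencies of the finitely many cells meeting $I_j$ tend to infinity. By \eqref{expand} and Lemma \ref{lem-sym},
\[
(F',S')-u_{\chi\sigma}\to0\quad\text{uniformly on }I_j\times\T^d .
\]
As $\cU$ is open, $(F',S')$ takes values in $\cU$ once the frequencies are large.

Let $h(t,x,\vartheta)$ be continuous, periodic in $\vartheta$ and supported in a cell. Then
\[
\int h\big(t,x,\lambda(\xi\cdot x-ct)\big)\,dx\to\int\langle h(t,x,\cdot)\rangle\,dx
\]
uniformly in $t$. This follows by approximating $h$ uniformly by trigonometric polynomials in $\vartheta$ with smooth coefficients, and integrating by parts in $x$.

We apply this to the change in each integrand of \eqref{A}--\eqref{D}. Note that $|c\chi\sigma a|^2=\kappa(\chi\sigma)^2$, and that the cross term $c\chi\sigma\,v\cdot a$ in the kinetic energy has average zero. The integrated forms of \eqref{a}--\eqref{d} thus give \eqref{A}--\eqref{D} on $I_j$, provided the frequencies involved exceed a threshold depending on $j$. Each cell meets finitely many $I_j$, so all these requirements can be met together. This proves Proposition \ref{prop}. \qed

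\section{Proof of main results}

\subsection{Solutions with prescribed energy}\label{subsec-lim}

Let $(\bar y,\bar S)$ be a subsolution satisfying \eqref{init}. Define $e^{\rm l}:=\bar\cE+\bar m$, which tends to $E_0$ as $t\to0$. Let $e$ be continuous, with $e(0)=E_0$ and $e>e^{\rm l}$ for $t>0$. Starting from $(y^0,S^0)=(\bar y,\bar S)$, we construct subsolutions $(y^q,S^q)$ such that
\[
\Delta_q:=e-\cE_q-m_q>0\quad\text{on }(0,\infty).
\]
Put $\Theta(t)=2+\|\cof\bar F(t)\|_1$. The tolerances chosen below guarantee $\|\cof F^q\|_1\leq\Theta-1$.

Given $(y^q,S^q)$, choose a smooth $p(t)$ with $\frac14\Delta_q\leq\frac d2p\leq\frac12\Delta_q$, and replace $S^q$ by $S^q-p\cof F^q$. Since $\div\cof F^q=0$, the result is a subsolution, with Reynolds stress $R^q+pJ^qI$. As $\int J^q=1$, this raises $\cE_q$ by $\frac d2p$. It does not increase $m_q$, and by \eqref{eig} it raises $\mathsf N_q$ by at most $\Theta\Delta_q$.

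Now apply Proposition \ref{prop} to obtain $(y^{q+1},S^{q+1})$, with
\[
\eta_q=\min\Big\{\frac{\Delta_q}{18},\ 2^{-q-3}\min\{1,t,d_0,\dots,d_q\}\Big\},\qquad d_j(t):=\min_{|x-x'|\geq2^{-j}}|y^j(t,x)-y^j(t,x')| .
\]
Here $x,x'\in\R^d$. The functions $d_j$ are positive and continuous, because the $y^j$ are motions. By \eqref{D} and \eqref{A},
\begin{gather*}
\Delta_{q+1}\geq\tfrac12\Delta_q-\eta_q>0,\qquad\Delta_{q+1}+2m_{q+1}\leq\tfrac34\Delta_q+2m_q+\eta_q,\\
\mathsf N_{q+1}\leq\gamma\mathsf N_q+\Theta\Delta_q+\eta_q .
\end{gather*}
Let $X_q:=\mathsf N_q+8\Theta(\Delta_q+2m_q)$. Since $m_q\leq\mathsf N_q$, we have $X_q\leq17\Theta(\mathsf N_q+\Delta_q)$. It follows that
\begin{equation}\label{geom}
X_{q+1}\leq X_q-(1-\gamma)\mathsf N_q-\frac\Theta2\Delta_q\leq\Big(1-\frac{1-\gamma}{17\Theta}\Big)X_q .
\end{equation}
Moreover, \eqref{B} and the bound on $p$ give
\begin{equation}\label{incr}
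\|v^{q+1}-v^q\|_2^2+\|S^{q+1}-S^q\|_1+\|W(F^{q+1})-W(F^q)\|_1\leq X_q .
\end{equation}

The functions $\Theta$ and $X_0$ are bounded on bounded time intervals, and $X_0(t)\to0$ as $t\to0$. By \eqref{C}, \eqref{geom} and \eqref{incr}, all the iterates extend continuously to $t=0$ with the same values, in the norms below. Locally uniformly on $[0,\infty)$,
\[
y^q\to y\ \text{ in }C^0\cap W^{1,1},\qquad v^q\to\partial_ty\ \text{ in }L^2,\qquad(S^q,W(F^q))\to(S,\bar w)\ \text{ in }L^1 .
\]
In particular $\partial_t^2y=\div S$.

For each $t$ the increments are summable in $L^1$, so $F^q\to F=\nabla y$ and $W(F^q)\to\bar w<\infty$ a.e. By (H2), $\det F>0$ a.e. Hence $\bar w=W(F)$ and $DW(F^q)\to DW(F)$ a.e. Since $\mathsf N_q\to0$, \eqref{Ncontrols} gives $S=DW(F)$. Since also $\Delta_q\to0$, the energy of $y$ equals $e$.

Finally, $\|y-y^j\|_\infty\leq d_j/4$ for every $j$. So $y(t)$ separates any two points at distance at least $2^{-j}$, and is injective. It is continuous and $y(t)-x$ is periodic, so it is a homeomorphism. Thus $y$ is a global weak solution in the sense of Definition \ref{def-weak}. Summing the increments also gives
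\begin{equation}\label{close}
\begin{gathered}
\|y-\bar y\|_\infty+\|F-\bar F\|_1\leq t,\\
\|v-\bar v\|_2^2+\|W(F)-W(\bar F)\|_1\leq C(d,\Theta(t))\big(e-\bar\cE+\bar{\mathsf N}\big)(t).
\end{gathered}
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-2}]
For $(i)$, take $K=0$ and the subsolution of Theorem \ref{thm-init} (i). Then $e^{\rm l}=\bar\cE$ is bounded, and Subsection \ref{subsec-lim} applies.

For $(ii)$, let $K$ be given by Theorem \ref{thm-init} (ii). Define $A$ by \eqref{KA}, and then take $\ve'=\ve/A$. The relaxed solution of that theorem is a subsolution, and
\[
e^{\rm l}\leq\bar E+\frac12\int\tr\bar R_++A\int\tr\bar R_-\leq E_0+(3+2C_d)\ve .
\]
It remains to rename $\ve$.

For $(iii)$, take the subsolution from $(ii)$ and a small $t_*>0$. Choose $e$ as in $(i)$ with $e(t_*)=E_0+2\ve$, and either constant or strictly decreasing on $[t_*,\infty)$. This is possible because $e^{\rm l}\leq E_0+\ve$. The corresponding solution, shifted in time by $t_*$, has the required energy. As $t_*\to0$,
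\[
\Theta(t_*)\to2+\|\cof\nabla y_0\|_1,\qquad(e-\bar\cE+\bar{\mathsf N})(t_*)\to2\ve .
\]
By \eqref{init} and \eqref{close}, the data $(y,\partial_ty)(t_*)$ are as close to $(y_0,v_0)$ as we wish, if first $\ve$ and then $t_*$ are small.
\end{proof}

Theorem \ref{thm-1} follows, because different energy profiles give different solutions.

\section{Appendix}

For a vector field $f$ of mean zero, put
\[
\cR f:=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-(\div\Delta^{-1}f)I .
\]
This is a variant of the operator of \cite{DS13}. The field $\cR f$ is symmetric and $\div\cR f=f$. The operator $\cR$ has order $-1$, and $\cR\div$ is bounded on $C^\beta$ for $0<\beta<1$ by the Schauder estimates.

\begin{lemma}[Symmetrization]\label{lem-sym}
Let $y$ be a motion and let $\tilde S$ be smooth, with $\partial_t^2y=\div\tilde S$. There is a field $S$ such that $(y,S)$ is a relaxed solution and, at each time,
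\[
\|S-\tilde S\|_\infty\leq C\,\|J^{-1}\skw(\tilde SF^T)\|_{C^\beta}.
\]
The constant depends only on $d$, $\beta\in(0,1)$ and $\|F^{\pm1}\|_\infty$.
\end{lemma}

\begin{proof}
Let $\Omega=(J^{-1}\skw(\tilde SF^T))\circ y^{-1}$ and
\[
S=\tilde S+\big((\cR\div\Omega-\Omega)\circ y\big)\cof F .
\]
The Piola identity gives $\div S=\div\tilde S$. Since $(\cof F)F^T=JI$, the matrix $SF^T$ is symmetric. The estimate holds because $y$ is bi-Lipschitz and $\cR\div$ is bounded on $C^\beta$.
\end{proof}

Korn's inequality fails in $L^\infty$. The following bound replaces it in Lemma \ref{lem-stage}.

\begin{lemma}\label{lem-adv}
Every smooth vector field $V$ on $\T^d$, with symmetric gradient $D$, satisfies
\[
\|V\cdot\nabla V\|_2\leq C_d\|D\|_\infty\|V\|_2 .
\]
\end{lemma}

\begin{proof}
Let $b=V\cdot\nabla V$, and let $DV$ denote the matrix $D$ applied to $V$. Then
\[
\div(b-V\div V)=\tr\big((\nabla V)^2\big)-(\div V)^2\leq|D|^2,\qquad\nabla|V|^2=4DV-2b,
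\]
and $b\cdot V=DV\cdot V$. Multiplying the inequality by $|V|^2$ and integrating by parts gives
\[
2\int|b|^2\leq\int|V|^2|D|^2+4\,DV\cdot b-2(DV\cdot V)\div V .
\]
Young's inequality completes the proof.
\end{proof}

\end{document}
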